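# The Fino–Vezzoni conjecture for families of Kähler manifolds and in algebraic codimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fino and Vezzoni conjectured that a compact complex manifold with both a balanced metric and a pluriclosed metric is Kähler. We prove this for every holomorphic submersion with Kähler base and Kähler fibres, and for every $n$-fold of algebraic dimension at least $n-1$. We prove the Streets–Tian conjecture for the same manifolds. The starting point is a global form of the Jacobi-type identity that characterises pluriclosed metrics on two-step nilpotent Lie groups.

## 1. Introduction

Let $X$ be a compact connected complex manifold of dimension $n\ge2$. A Hermitian form $\omega$ is *pluriclosed* if $\partial\bar\partial\omega=0$ and *balanced* if $d\omega^{n-1}=0$. It is *Hermitian-symplectic* if it is the $(1,1)$-part of a closed real $2$-form; it is then pluriclosed.

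**Conjecture (Fino–Vezzoni [FV1]).** If $X$ has a balanced metric and a pluriclosed metric, then $X$ is Kähler.

**Conjecture (Streets–Tian [ST], see also [LZ]).** If $X$ has a Hermitian-symplectic metric, then $X$ is Kähler.

### Previous results

Chiose [Ch] proved that a pluriclosed manifold in Fujiki's class $\mathcal C$ (bimeromorphic to a Kähler manifold) is Kähler. This settles both conjectures when the algebraic dimension $a(X)$ equals $n$. Verbitsky [Ve] settled them for twistor spaces.

Most other cases of the first conjecture assume symmetry or a special metric. They include nilmanifolds [FV2, AN], homogeneous torus bundles over flag manifolds [FGV], and manifolds satisfying parallel-torsion conditions [P1, P2]. Kwong [Kw] recently proved it for all compact discrete quotients of homogeneous spaces with compact isotropy.

The second conjecture is known for surfaces [LZ, ST] and for compact homogeneous quotients [P3]. C. Li [Li] proved it for submersions with Kähler base and fibres under additional hypotheses, which cover isotrivial families and families of tori.

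### New results

Consider the following two conditions.

- **(A)** There is a holomorphic submersion from $X$ onto a compact manifold, with base and fibres in class $\mathcal C$ (for example, Kähler).
- **(B)** There is a dominant meromorphic map from $X$ to a compact Kähler manifold of dimension $n-1$. This holds whenever $a(X)\ge n-1$.

**Theorem 1.** *Both conjectures hold for every $X$ satisfying (A) or (B).*

No symmetry is assumed, and in (B) the singular fibres are arbitrary. To my knowledge, the Fino–Vezzoni statement is new already for principal torus bundles over arbitrary projective manifolds. The Streets–Tian statement removes the additional hypotheses of [Li]. The conjectures for general $X$ are not proved here.

Let $f:X\to B$ be a holomorphic surjection onto a compact Kähler manifold. Call $\gamma\in H^2(B,\mathbb R)$ an *obstruction class* if $f^*\gamma=0$ and $\gamma^{1,1}$ is nonzero and pseudoeffective. Theorem 1 follows from a structure theorem.

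**Theorem 2.** *Let $X$ be pluriclosed and non-Kähler, and assume (A) or (B). Then some modification $X'$ of $X$ has a holomorphic surjection $f:X'\to B$, with connected fibres and Kähler base, that admits an obstruction class.*

### The idea

Let $\alpha_a$ be the components of the bracket of a two-step nilpotent Lie algebra in an orthonormal basis of its centre. Barberis [Ba, §§5, 7] splits the bracket into its $J$-invariant and $J$-anti-invariant parts $\alpha_a^\pm$. For a two-step complex structure, her pluriclosed criterion reads
$$\sum_a\alpha_a^+\wedge\alpha_a^+=\sum_a\alpha_a^-\wedge\alpha_a^-. \tag{1}$$
In her examples built from Hermitian symmetric pairs, (1) is the Jacobi identity, and the span of the $\alpha_a^+$ contains a positive form.

We replace the bracket by the curvature of a fibration, a $2$-form with values in a variation of Hodge structure. Identity (1) survives in cohomology. The following theorem then produces a positive element in the span.

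**Theorem 3.** *Let $B$ be a compact Kähler manifold of dimension $m$, and let $\alpha_1,\dots,\alpha_r\in H^{1,1}(B,\mathbb R)$ be not all zero. If $m\ge2$, assume that*
$$\sum_a(\mu^*\alpha_a)^2\cdot\kappa^{m-2}\ge0$$
*for every modification $\mu:B'\to B$ and every Kähler class $\kappa$ on $B'$. Then the span of the $\alpha_a$ contains a nonzero pseudoeffective class.*

The proof maximises a volume, an idea used for invariant metrics in [Kw] and for curve classes in [LX]. It needs the transcendental Morse inequality. For projective bases, and hence for $a(X)\ge n-1$, this is Witt Nyström's theorem [WN]. For general Kähler bases it is Tosatti's recent theorem [To].

## 2. Proof of Theorem 3

We use the following facts from [De, Bo, WN, To].

**(V1)** The pseudoeffective cone $\mathcal E$ is closed, convex and contains no line. The volume is continuous on $\mathcal E$, homogeneous of degree $m$, and positive exactly on the interior (the big classes). It is invariant under modifications, does not decrease when a pseudoeffective class is added, and equals $A^m$ for $A$ nef.

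**(V2)** Call a Kähler current *regular* if it has analytic singularities with rational coefficient and is smooth off its polar set. Every Kähler current is cohomologous to a regular one with no larger Lelong numbers. The regularised maximum of the potentials of two cohomologous regular currents defines a regular current, whose polar set is the intersection of theirs.

**(V3)** Resolving the singularities of a regular current in a big class $L$ gives $\mu^*L=A+E$. Here $A$ is nef and $E$ is the divisorial part of the pulled-back current. We have $\operatorname{vol}L=\sup A^m$, and $A^m$ does not decrease when the current becomes less singular.

**(V4)** If $A,A'$ are nef, then $\operatorname{vol}(A-A')\ge A^m-mA^{m-1}\cdot A'$, where the volume is zero outside $\mathcal E$.

The case $m=1$ is trivial. Let $m\ge2$, and suppose that the span meets $\mathcal E$ only in $0$. Choose a linear form $\lambda$ that vanishes on all $\alpha_a$ and is positive on $\mathcal E\setminus\{0\}$. Let $L$ maximise the volume on the compact set $\mathcal E\cap\{\lambda=1\}$, and put $V=\operatorname{vol}L>0$. Then $\operatorname{vol}\le V\lambda^m$ on $\mathcal E$. We omit pullbacks in intersection numbers.

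**Step 1: first variation.** Let $\mu_j^*L=A_j+E_j$ be any decompositions as in (V3), on modifications $B_j$, with $A_j^m\to V$. Write an arbitrary real $(1,1)$-class as $\gamma=H_1-H_2$ with $H_1,H_2$ Kähler. As in [BDPP], apply (V4) to $A_j+tH_1$ and $tH_2$. For small $t>0$ this gives
$$V(1+t\lambda(\gamma))^m\ \ge\ \operatorname{vol}(L+t\gamma)\ \ge\ A_j^m+mt\,A_j^{m-1}\cdot\gamma-Ct^2 .$$
The constant $C$ is independent of $j$. Indeed, if $H$, $H-L$, $H-H_1$ and $H-H_2$ are Kähler, then all top products of $A_j,H_1,H_2$ lie in $[0,H^m]$.

Let $j\to\infty$ and then $t\to0$, and repeat with $-\gamma$. We obtain
$$A_j^{m-1}\cdot\gamma\to V\lambda(\gamma),\qquad \operatorname{vol}(L+t\gamma)\ge V+mtV\lambda(\gamma)-Ct^2. \tag{2}$$

**Step 2: removing divisorial poles.** Let $D$ be a prime divisor. Since $\lambda(D)>0$, (2) gives $\operatorname{vol}(L+tD)>V$ for some $t>0$.

If every Kähler current in $L+tD$ had generic Lelong number at least $t$ along $D$, then (V3) would give $\operatorname{vol}(L+tD)\le V$. So one of them has generic Lelong number less than $t$. Another has generic Lelong number at least $t$, namely $t[D]$ plus any Kähler current in $L$. A convex combination has generic Lelong number exactly $t$. Subtracting $t[D]$ gives a Kähler current in $L$ with generic Lelong number zero along $D$.

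Apply this to the finitely many polar divisors of one regular current, and use (V2). We get a regular current $T_0=\ell+i\partial\bar\partial\varphi_0$ in $L$ whose polar set $Z$ has codimension at least two.

Since $H^{2m-2}(Z,\mathbb R)=0$, the space $H^{2m-2}(B,\mathbb R)$ is spanned by closed forms supported in one compact set $K\subset B\setminus Z$.

**Step 3: metrics that converge on $K$.** By (V2) and (V3), we may take the currents in Step 1 to be less singular than $T_0$. Then $\mu_j$ is an isomorphism over $B\setminus Z$, and $E_j$ lies over $Z$. Moreover $\mu_j^*T_0-[E_j]$ is a positive current in $A_j$.

Fix a Kähler form $\eta_j$ on $B_j$. For small $\varepsilon>0$,
$$\mu_j^*T_0-[E_j]+\varepsilon\eta_j+\varepsilon^2 i\partial\bar\partial\mu_j^*\varphi_0$$
is a Kähler current in the Kähler class $A_j+\varepsilon[\eta_j]$. Its potential relative to a Kähler form in that class is smooth off $\mu_j^{-1}Z$ and tends to $-\infty$ along $\mu_j^{-1}Z$. Take the regularised maximum of this potential with a very negative constant. The result is a Kähler form $\kappa_j$ that agrees with the current on $K$.

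By (2), we can choose $\varepsilon=\varepsilon_j$ so small that
$$\kappa_j\to T_0\ \text{uniformly on }K,\qquad [\kappa_j]^m\to V,\qquad [\kappa_j]^{m-1}\cdot\alpha_a\to0 .$$

**Step 4: conclusion.** Let $h_{aj}$ be the $\kappa_j$-harmonic representative of $\mu_j^*\alpha_a$. Its trace is constant, so the Hodge–Riemann identity gives
$$\|h_{aj}\|^2=\frac{m^2\,(\alpha_a\cdot[\kappa_j]^{m-1})^2}{m!\,[\kappa_j]^m}-\frac{\alpha_a^2\cdot[\kappa_j]^{m-2}}{(m-2)!}.$$
Summing over $a$ and using the hypothesis, we get $\|h_{aj}\|\to0$. Hence $h_{aj}\to0$ in $L^2(K)$ for a fixed metric.

For every closed $(2m-2)$-form $\Gamma$ supported in $K$, it follows that $\alpha_a\cdot[\Gamma]=\int_Kh_{aj}\wedge\Gamma\to0$. By Poincaré duality all $\alpha_a$ vanish, a contradiction. ∎

## 3. Forms with values in a variation of Hodge structure

Let $(\mathbb V,\nabla,Q)$ be a real polarised variation of Hodge structure of weight one on a Kähler manifold $(B,\kappa)$ of dimension $m$. Thus $\mathbb V_{\mathbb C}=\mathcal H^{1,0}\oplus\mathcal H^{0,1}$, and $iQ(e,\bar e)>0$ for $0\ne e\in\mathcal H^{1,0}$.

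A $(p,q)$-form with values in $\mathcal H^{r,s}$ has *total type* $(p+r,q+s)$. Write $\nabla=D'+D''$ with components of total types $(1,0)$ and $(0,1)$. Deligne's Kähler identities hold for these operators [Zu, §§1–2]. In particular, $\Delta_\nabla=2\Delta_{D'}=2\Delta_{D''}$ preserves total type and commutes with $\Lambda$. If $B$ is compact, a $\nabla$-exact form of pure total type is $D'D''$-exact.

In a unitary frame $e_j$ of $\mathcal H^{1,0}$, a $2$-form of total type $(2,1)$ is
$$\tau=\sum a_j\otimes e_j+\sum s_j\otimes\bar e_j,$$
with $a_j$ of type $(1,1)$ and $s_j$ of type $(2,0)$. Then
$$iQ(\tau\wedge\bar\tau)=\sum a_j\wedge\bar a_j-\sum s_j\wedge\bar s_j .\tag{3}$$
For $m\ge2$ the Hodge–Riemann relations give a constant $c_m>0$ such that
$$\Lambda\tau=0\quad\Longrightarrow\quad iQ(\tau\wedge\bar\tau)\wedge\kappa^{m-2}=-c_m|\tau|^2\kappa^m. \tag{4}$$
For $m=1$, $\Lambda\tau=0$ implies $\tau=0$.

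## 4. Submersions

**Proposition 4.** *Let $f:X\to B$ be a holomorphic submersion of compact manifolds, with Kähler base and connected Kähler fibres. Suppose that $X$ has a real $(1,1)$-form $\omega$ that is positive on the fibres and satisfies $\partial\bar\partial\omega=0$. Then $X$ is Kähler or $f$ admits an obstruction class.*

*Proof.* We may assume that $m=\dim B$ and the fibre dimension $k$ are positive. We improve $\omega$ along the Leray filtration, in the spirit of the Kähler criteria of Blanchard [Bl] and Li [Li].

Let $\mathcal F^p$ be the ideal generated by pullbacks of $p$-forms on $B$. Locally over $B$, a form $\phi\in\mathcal F^p$ of degree $p+q$ is $\sum_{|I|=p}dx^I\wedge\phi_I$. We call the restrictions of the $\phi_I$ to the fibres its *coefficients*.

The coefficients are closed exactly when $d\phi\in\mathcal F^{p+1}$. In that case their classes define a $p$-form $\langle\phi\rangle$ with values in $R^qf_*\mathbb C$, and $\langle d\phi\rangle=\nabla\langle\phi\rangle$ for the Gauss–Manin connection. A closed $p$-form in $\mathcal F^p$ is a pullback from $B$.

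An *allowed change* replaces $\omega$ by $\omega+\bar\partial\xi+\partial\bar\xi$, where $\xi$ is a $(1,0)$-form. It preserves $\partial\bar\partial\omega=0$ and adds $\partial\bar\partial\xi$ to the closed form $\partial\omega$. The Hodge and Bott–Chern numbers of the fibres are constant, so the fibrewise equations below can be solved smoothly in the base point [KS].

**Step 1: making $\omega$ Kähler on the fibres.** On a fibre $X_b$, the $\partial\bar\partial$-lemma gives $\xi$ such that $\chi=\omega+\bar\partial\xi+\partial\bar\xi$ is closed. This form is cohomologous to $\omega-\partial\xi-\overline{\partial\xi}$.

Let $\eta$ be a Kähler form on $X_b$, let $t\ge0$, and let $Y\subset X_b$ be a subvariety of dimension $p>0$. Then
$$\int_Y(\chi+t\eta)^p=\sum_j\binom p{2j}\binom{2j}j\int_Y(\omega+t\eta)^{p-2j}\wedge(\partial\xi)^j\wedge(\overline{\partial\xi})^j>0. \tag{5}$$
By the Demailly–Păun criterion [DP], these inequalities imply that $[\chi]$ is a Kähler class.

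Adding $i\partial\bar\partial u$ is also an allowed change. So an allowed change makes $\omega$ Kähler on all fibres near $X_b$. Patch the forms $\xi$ by a partition of unity on $B$. We may now assume that $\omega$ is Kähler on every fibre, and hence $\partial\omega\in\mathcal F^1$.

**Step 2: arranging $\partial\omega\in\mathcal F^2$.** In holomorphic coordinates on $B$, write
$$\partial\omega=\sum dt_j\wedge\phi_j+\sum d\bar t_j\wedge\sigma_j .$$
The coefficients are closed, of types $(1,1)$ and $(2,0)$ respectively.

Put $v=f_*\omega^k>0$. Fix one coordinate $t$, and write $[\phi]=c[\omega]+\phi_0$ on the fibre, with $\phi_0$ primitive. Integrating $\partial\omega^k$ and $\partial\bar\partial\omega^k$ over the fibres gives
$$v_t=kcv,\qquad v_{t\bar t}=k(k-1)(|c|^2v-N),$$
where
$$N=\int_{X_b}(\sigma\wedge\bar\sigma-\phi_0\wedge\bar\phi_0)\wedge\omega^{k-2}.$$
For $k=1$ put $N=0$; in that case $\sigma$ and $\phi_0$ vanish automatically. By the Hodge–Riemann relations, $N\ge0$, with equality only if $\sigma=0$ and $\phi_0=0$. Therefore
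$$(\log v)_{t\bar t}=-k|c|^2-k(k-1)N/v\le0 .$$

Since $B$ is compact, $v$ is constant. Hence all $\sigma_j$ vanish on the fibres and all $\phi_j$ are exact there. Solve $\phi_j=-\partial\bar\partial u_j$ on each fibre, with $u_j$ of mean zero. Then $\xi=\sum u_j\,dt_j$ is globally defined. The corresponding change leaves $\omega|_{X_b}$ unchanged and achieves $\partial\omega\in\mathcal F^2$.

**Step 3: the global form of (1).** The class $[\omega|_{X_b}]$ is now flat. Thus $Q(e,e')=\int_{X_b}e\wedge e'\wedge\omega^{k-1}$ polarises $\mathbb V=R^1f_*\mathbb R$. The $2$-form $\tau=\langle\partial\omega\rangle$ is $\nabla$-closed of total type $(2,1)$, and
$$\partial\bar\partial f_*\omega^{k+1}=k(k+1)f_*(\partial\omega\wedge\bar\partial\omega\wedge\omega^{k-1})=k(k+1)\,Q(\tau\wedge\bar\tau). \tag{6}$$

Global flat sections are the harmonic $0$-forms, so their Hodge components are flat. Hence $\mathbb V=\mathbb V_0\oplus\mathbb V_1$ orthogonally, where $\mathbb V_0$ is a constant variation and $\mathbb V_1$ has no nonzero flat section. In a flat unitary frame for $\mathbb V_0$, write
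$$\tau=\sum a_j\otimes e_j+\sum s_j\otimes\bar e_j+\tau_1 .$$
The forms $a_j$, $s_j$ and $\tau_1$ are closed.

Let $\mu:B'\to B$ be a modification with a Kähler form $\kappa$, and let $h$ be the harmonic representative of $\mu^*\tau_1$. Since $\mu$ is surjective on fundamental groups, $\mu^*\mathbb V_1$ has no nonzero flat section. So the harmonic section $\Lambda h$ vanishes. For $m\ge2$, equations (3), (4) and (6) give
$$\sum_j\int_{B'}\mu^*(a_j\wedge\bar a_j)\wedge\kappa^{m-2}=\sum_j\int_{B'}\mu^*(s_j\wedge\bar s_j)\wedge\kappa^{m-2}+c_m\int_{B'}|h|^2\kappa^m\ \ge0. \tag{7}$$
For $m=1$, both $h$ and the $s_j$ vanish.

**Step 4: the case where some $[a_j]\ne0$.** By (7) and Theorem 3, the real span $W$ of the classes $[\operatorname{Re}a_j]$ and $[\operatorname{Im}a_j]$ contains a nonzero pseudoeffective class.

For a real flat section $e=\sum(z_je_j+\bar z_j\bar e_j)$, put
$$\gamma_e=Q(e,\tau+\bar\tau)=2\operatorname{Re}\sum(i\bar z_ja_j-iz_js_j).$$
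The classes $[\gamma_e]^{1,1}$ fill out $W$. So it suffices to show that $f^*\gamma_e$ is exact.

Choose a real $1$-form $\theta$ on $X$ whose restriction to each fibre is closed and represents $e$. Since $\nabla e=0$, the coefficients of $d\theta\in\mathcal F^1$ are exact. Write them as $du_j$ with $u_j$ of mean zero, and add $\sum u_j\,dx_j$ to $\theta$. Then $d\theta\in\mathcal F^2$, so $d\theta=f^*F$ for a form $F$ on $B$. Now
$$d f_*(\theta\wedge\omega^k)=vF-k\gamma_e .$$
Thus $f^*\gamma_e$ is exact, and $f$ admits an obstruction class.

**Step 5: the case where all $[a_j]=0$.** Taking $B'=B$ in Step 3 gives $s_j=0$ and $h=0$. So $\tau$ is exact, and $\tau=D'D''s$ for a smooth section $s$ of $\mathcal H^{1,0}$.

Choose a $(1,0)$-form $\xi$ on $X$ that restricts to the holomorphic form $s(b)$ on each $X_b$. Write
$$d\xi=\sum dt_j\wedge p_j+\sum d\bar t_j\wedge q_j .$$
The coefficients are closed, and $q_j$ has type $(1,0)$. Adding a form $\sum u_j\,dt_j$ to $\xi$ as before, we make the coefficients $p_j$ harmonic.

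Then $\bar\partial\xi\in\mathcal F^1$ has closed coefficients, and $\langle\bar\partial\xi\rangle=D''s$. Consequently $\partial\bar\partial\xi=d\bar\partial\xi$ lies in $\mathcal F^2$ and satisfies $\langle\partial\bar\partial\xi\rangle=\tau$.

The allowed change by $-\xi$ leaves $\omega|_{X_b}$ unchanged and makes $\langle\partial\omega\rangle=0$. The coefficients of $\partial\omega$ are now exact $1$-forms of pure type, so they vanish. Hence $\partial\omega\in\mathcal F^3$, and $\partial\omega=f^*\rho$ for a form $\rho$ on $B$.

Since $\partial f_*\omega^{k+1}=(k+1)v\rho$, the real $(1,1)$-form
$$\omega-\frac{f^*f_*\omega^{k+1}}{(k+1)v}$$
is closed. It is positive on the fibres. Adding the pullback of a large Kähler form on $B$ gives a Kähler form on $X$. ∎

## 5. Fibrations in curves

Call a holomorphic surjection $f:X\to B$ of compact manifolds *good* if:

- $B$ is Kähler;
- $f$ is projective locally over $B$;
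- $f$ is a submersion with connected one-dimensional fibres over $B^0=B\setminus D$, where $D$ is a simple normal crossing divisor.

Write $m=\dim B$, $X_U=f^{-1}(U)$ and $X^0=f^{-1}(B^0)$. The *degree* of a class or form means its integral over a smooth fibre.

**Lemma 5.** *If $X$ satisfies (B), then some modification of $X$ has a good fibration.*

*Proof.* Resolve the map and take its Stein factorisation. The new base is finite over a Kähler manifold, so it has a Kähler resolution $B$. After further blow-ups of $B$, the strict transform $\hat X\to B$ is flat [Hi] and is smooth outside a simple normal crossing divisor.

On each irreducible component of a fibre $\hat X_b$, choose a general point and a local holomorphic function on $\hat X$ whose restriction to the fibre has an isolated zero there. The zero divisors are finite over a neighbourhood of $b$. Their sum is ample on $\hat X_b$, hence relatively ample near $b$. So $\hat X\to B$ is locally projective. Take a projective resolution of $\hat X$ that is an isomorphism over $B^0$. ∎

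### 5.1 A Kähler criterion

Kähler criteria for elliptic fibrations go back to Nakayama [Na]. We prove the version we need.

**Lemma 6.** *Let $f$ be good. If $X$ has a closed real $(1,1)$-form $\chi$ of positive degree, then $X$ is in class $\mathcal C$.*

*Proof.* Let $g$ be the genus of the fibres. For a locally projective morphism of manifolds that is smooth outside a normal crossing divisor, the sheaves $R^if_*K_X$ are locally free [Ko, Mo]. By duality, so are the $R^if_*\mathcal O_X$. Hence $R^1f_*\mathcal O_X$ is locally free of rank $g$, and $R^2f_*\mathcal O_X=0$.

*A global ideal.* Let $c\in H^2(X,\mathbb Z)$ have degree greater than $2g$. Over a small ball $U$ we have $c=c_1(M)$ for a line bundle $M$, unique up to $\exp H^1(X_U,\mathcal O)$. Choose a frame $\xi_1,\dots,\xi_g$ of $R^1f_*\mathcal O_X$ on $U$, and consider
$$\mathcal M=M\otimes\exp\Big(\sum z_j\xi_j\Big)\quad\text{on }X_U\times\mathbb C^g .$$

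Let $\mathfrak B$ be its relative base ideal over $U\times\mathbb C^g$. Let $\mathfrak b$ be the coherent ideal on $X_U$ generated by the restrictions of $\mathfrak B$ to all slices $X_U\times\{z\}$. Equivalently, $\mathfrak b$ is the smallest coherent ideal whose pullback contains $\mathfrak B$.

Changing $M$ or the frame amounts to a substitution $z\mapsto A(b)z+z_0(b)$. So the ideals $\mathfrak b$ glue to an ideal on $X$. This ideal is trivial on $X^0$ because the degree exceeds $2g$.

Let $\mu:X'\to X$ be a projective modification, an isomorphism over $X^0$, with $\mathfrak b\mathcal O_{X'}=\mathcal O(-E)$. For each $x\in X'_U$, Cartan's Theorem A gives a section $s$ of $\mu^*\mathcal M(-E)$ with $s(x,\cdot)\not\equiv0$. For general $z$, the product $s(\cdot,z)s(\cdot,-z)$ does not vanish at $x$. Thus $(\mu^*M(-E))^{\otimes2}$ is globally generated. This product trick is familiar from abelian varieties [PP].

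*A global contraction.* Write $[\chi]=2\sum r_lc_l$, with $r_l>0$ and integral classes $c_l$ of degree greater than $2g$. On a common modification $X'$, each $2(c_l-E_l)$ is, locally over $B$, the class of a globally generated bundle $N_l$.

Let $X'_U\to Z_U$ be the Stein factorisation of the morphism over $U$ defined by $N=\bigotimes N_l$. It identifies two points exactly when they are joined by a chain of vertical curves on which $\sum(c_l-E_l)$ vanishes. This description is independent of $U$, so these maps glue to a bimeromorphic morphism $X'\to Z$.

By Hironaka's Chow lemma [Hi], there is a modification $X''\to X'$ with a line bundle $P$ that is ample over $Z$. For large $q$, the bundle $A=N^{\otimes q}\otimes P$ is relatively ample over each member of a finite cover of $B$.

*A Kähler form.* Let $0<\varepsilon<\min r_l/q$, and let $\chi''$ be a smooth form in the Bott–Chern class $\chi-2\sum r_lE_l+\varepsilon c_1(P)$ on $X''$. Over $U$ its de Rham class is
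$$\varepsilon c_1(A)+\sum(r_l-\varepsilon q)c_1(N_l).$$
A real Bott–Chern $(1,1)$-class that is trivial in de Rham cohomology is the Chern class of some $\exp\xi$ with $\xi\in H^1(\mathcal O)$. After twisting $A$ by such a bundle, the displayed formula therefore holds in Bott–Chern cohomology. The twist preserves relative ampleness, which is a numerical condition on the fibres.

Hence, after refining the cover, $\chi''+i\partial\bar\partial u_U$ is Kähler on $X''_U$ for some smooth $u_U$. Patching the $u_U$ by a partition of unity on $B$ gives a closed form that is positive on the kernel of the differential of $X''\to B$. Adding the pullback of a large Kähler form makes it Kähler. ∎

### 5.2 Local flat connections

Now let $f$ be good with fibres of genus one, and put $\mathbb V=R^1f_*\mathbb R$ on $B^0$. We identify $\mathbb V$ with the first homology of the fibres by Poincaré duality.

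For a real $1$-form $\theta$ of total type $(1,1)$, with values in $\mathbb V$ or $f^*\mathbb V$, put
$$\beta(\theta)=\tfrac12Q(\theta\wedge\theta).$$
In a unitary frame, $\theta=\zeta\otimes\bar e+\bar\zeta\otimes e$ with $\zeta$ of type $(1,0)$, and $\beta(\theta)=i\zeta\wedge\bar\zeta$. Hence
$$0\le\beta(\theta+\theta')\le2\beta(\theta)+2\beta(\theta'). \tag{8}$$

Over a small ball $U$, choose a relatively ample bundle $M$ of degree $d$. The points $p$ of a smooth fibre with $\mathcal O(dp)\cong M|_{X_b}$ differ from each other by torsion. Taking one of them as origin, write the family locally as $\mathbb C/(\mathbb Z+\varpi\mathbb Z)$, with coordinate $w=x+\varpi y$ and homology basis $\delta_1,\delta_2$. The form
$$\theta_U=dx\otimes\delta_1+dy\otimes\delta_2$$
is independent of these local choices and is $\nabla$-closed on $X_U\cap X^0$.

It has total type $(1,1)$, because $dx+\varpi\,dy=dw-y\,d\varpi$ has type $(1,0)$. The form $\beta(\theta_U)=dx\wedge dy$ is the classical Betti form, of degree one. On overlaps the origins differ by translations, so
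$$\theta_U-\theta_{U'}=f^*b_{UU'}$$
for a closed $\mathbb V$-valued $1$-form $b_{UU'}$.

Fix a Kähler form $\kappa_0$ on $B$. On $B^0$ use the complete Poincaré-type metric
$$\kappa=\kappa_0+\varepsilon i\partial\bar\partial\psi,\qquad \psi=-\sum\log(-\log|\sigma_l|^2).$$
Here the $\sigma_l$ define the components of $D$, their norms are small, and $\varepsilon>0$ is small. Then $\kappa\ge c\kappa_0$ for some $c>0$, and $d\psi$ and $\partial\bar\partial\psi$ are $\kappa$-bounded.

We will use the following principle.

> (∗) Suppose that a closed semipositive $(1,1)$-form, defined off an analytic set, has locally finite mass. Then so does its pullback by any meromorphic map whose image is not contained in that set.

To see this, extend the form by the Skoda–El Mir theorem and pull back its local potentials to a resolution of the map.

**Lemma 7.** *The form $\beta(\theta_U)$ has locally finite mass on $X_U$. For every smooth semipositive $(1,1)$-form $\omega$ on $X$, so does $\beta(\theta_U)\wedge\omega\wedge f^*\kappa^{m-1}$.*

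*Proof.* By local projectivity, the family defines an algebraic curve over the field of meromorphic functions on $U$, after shrinking $U$. Over a finite extension, it acquires one of the above origins and a level $3$ structure. So a proper generically finite cover of $X_U$ maps meromorphically to the semistable modular elliptic surface of level $3$, compatibly with Betti forms. By (∗), it suffices to prove the first assertion for that surface.

Near a singular fibre the family is $\mathbb C^*/q^{\mathbb Z}$. The Betti form is a positive multiple of $i\partial\bar\partial u$, where
$$u=\frac{(\log|z|)^2}{-\log|q|}+\log|q| .$$
Near each point of the singular fibre we can choose the coordinate $z$ with $C^{-1}|q|\le|z|\le C$. Then $u$ is bounded above, so it extends as a plurisubharmonic function. This proves the first assertion.

For the second, let $T$ be the closed positive extension of $\beta(\theta_U)$, and let $\eta$ be a Kähler form on $X_U$. Write $D=\{t_1\cdots t_r=0\}$ locally, and put
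$$\psi_\delta=-\sum_{l\le r}\log\big(-\log(|t_l\circ f|^2+\delta)\big),\qquad\pi_\delta=i\partial\bar\partial\psi_\delta .$$
Then $i\partial\psi_\delta\wedge\bar\partial\psi_\delta\le r\pi_\delta$. Let $S$ be a closed positive current of bidimension $(1,1)$ and $\rho$ a cutoff function. Stokes' theorem and the Cauchy–Schwarz inequality give
$$\int\rho^2S\wedge\pi_\delta\le4r\int S\wedge i\partial\rho\wedge\bar\partial\rho .$$

Apply this to $S=T\wedge\pi_\delta^p\wedge\eta^{m-1-p}$. By induction on $p$, the local masses of $T\wedge\pi_\delta^p\wedge\eta^{m-p}$ are bounded independently of $\delta$. Locally $\omega\le C\eta$ and $f^*\kappa\le C(\eta+\pi_0)$, so Fatou's lemma finishes the proof. ∎

### 5.3 The alternative

**Proposition 8.** *Let $f$ be good. Suppose that $X$ has a smooth semipositive $(1,1)$-form $\omega$ with $\partial\bar\partial\omega=0$ and with positive degree on some smooth fibre. Then $X$ is in class $\mathcal C$ or $f$ admits an obstruction class.*

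*Proof.* If the genus is not one, apply Lemma 6 to $\pm c_1(X)$. So assume that the genus is one.

The distribution $f_*\omega$ is pluriharmonic on $B$, hence constant. Normalise it to $1$. Lemma 7 and (8), integrated over the fibres, show that the $b_{UU'}$ are square integrable, locally on $U\cap U'$, for both $\kappa$ and $\kappa_0$.

Take a finite partition of unity $\rho_U$ on $B$, and put $\theta=\sum\rho_U\theta_U$. Then
$$\nabla\theta=f^*F,\qquad F|_{U'}=\sum_Ud\rho_U\wedge b_{UU'} .$$
The form $F$ is real, closed and in $L^2(B^0,\kappa)$. Its components have total types $(2,1)$ and $(1,2)$.

**Case 1: $\mathbb V$ has a nonzero flat section.** We can then choose $\delta_1$ to be monodromy invariant. The function $-\operatorname{Im}\varpi$ is well defined, negative and pluriharmonic on $B^0$. It extends to a plurisubharmonic function on $B$, so it is constant. Hence $\mathbb V$ is a constant variation.

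Write $\theta_U=\zeta_U\otimes\bar e+\bar\zeta_U\otimes e$ in a flat unitary frame. The $\zeta_U$ and the corresponding components of the $b_{UU'}$ are holomorphic $1$-forms that are locally square integrable. They therefore extend across the divisors. So $\zeta=\sum\rho_U\zeta_U$ is smooth on $X$, and $d\zeta$ is the pullback of a smooth closed form on $B$ with no $(0,2)$-part.

By Hodge theory, after subtracting from $\zeta$ the pullback of a $(1,0)$-form, we have
$$d\zeta=f^*(a+s),$$
with $a$ harmonic of type $(1,1)$ and $s$ closed of type $(2,0)$. It follows that
$$\partial\bar\partial(\zeta\wedge\bar\zeta)=f^*(a\wedge\bar a-s\wedge\bar s).$$
If $m\ge2$, integrate this against $\omega\wedge f^*\Gamma$ for all closed $(m-2,m-2)$-forms $\Gamma$. We obtain the analogue of (1):
$$[a\wedge\bar a]=[s\wedge\bar s]\quad\text{in }H^{2,2}(B).$$

If $a\ne0$, Theorem 3 applies to $[\operatorname{Re}a]$ and $[\operatorname{Im}a]$. So $[\operatorname{Re}(z(a+s))]$ is an obstruction class for some $z\in\mathbb C$.

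If $a=0$, then $s=0$. The form $i\zeta\wedge\bar\zeta$ is then closed of degree one, and Lemma 6 applies.

**Case 2: $\mathbb V$ has no nonzero flat section.** We show that $X$ is in class $\mathcal C$.

*Making the curvature harmonic.* The $L^2$-cohomology of $\mathbb V$ on $(B^0,\kappa)$ equals intersection cohomology and is therefore finite dimensional [CKS, KK]. So there is a bounded Green operator $G$. Since $\kappa$ is complete, $L^2$ harmonic forms are closed and the Hodge decompositions for $\nabla$ and $D'$ hold.

Write $F=h+\nabla b$, with $h$ harmonic and $b=\nabla^*GF$. The form $b$ is real, smooth and in $L^2$.

We may assume that $b$ has total type $(1,1)$. Indeed, $D'b^{2,0}=0$, so $b^{2,0}=h'+D'u$, where $h'$ is harmonic and $u$ is a smooth $L^2$ section of $\mathcal H^{1,0}$. The Kähler identities and completeness give $\|D''u\|=\|D'u\|<\infty$. Subtract $h'+\bar h'+\nabla(u+\bar u)$ from $b$.

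Now replace $\theta$ by $\theta-f^*b$, and omit $f^*$ from the notation. Then
$$\nabla\theta=\tau+\bar\tau,$$
where $\tau=h^{2,1}$ is harmonic and in $L^2$. The section $\Lambda\tau$ is flat, hence zero. Put $\beta=\beta(\theta)$. By Lemma 7 and (8),
$$I:=\int_{X^0}\beta\wedge\omega\wedge\kappa^{m-1}<\infty .$$

*The curvature vanishes.* For $m=1$, $\Lambda\tau=0$ already gives $\tau=0$. Let $m\ge2$. Comparing types in $d\beta=Q(\nabla\theta\wedge\theta)$ gives
$$\bar\partial\beta=Q(\bar\tau\wedge\theta),\qquad\partial\bar\partial\beta=-Q(\tau\wedge\bar\tau).$$
Since $\partial\bar\partial\omega=0$,
$$\partial\bar\partial\beta\wedge\omega=\partial(\bar\partial\beta\wedge\omega)-\bar\partial(\partial\beta\wedge\omega)-\partial\bar\partial(\beta\wedge\omega). \tag{9}$$

Take compactly supported cutoff functions $\rho_\nu=\rho(\psi/\nu)$ on $B^0$ that increase to $1$. They satisfy $|d\rho_\nu|+|\partial\bar\partial\rho_\nu|\le C/\nu$. By (4), (9) and Stokes' theorem,
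$$c_m\int_{B^0}\rho_\nu|\tau|^2\kappa^m\le2\Big|\int_{X^0}\partial\rho_\nu\wedge Q(\bar\tau\wedge\theta)\wedge\omega\wedge\kappa^{m-2}\Big|+\Big|\int_{X^0}\partial\bar\partial\rho_\nu\wedge\beta\wedge\omega\wedge\kappa^{m-2}\Big| .$$
The last term is at most $CI/\nu$.

For the first term on the right, write $\partial\rho_\nu\wedge\bar\tau\wedge\kappa^{m-2}=\xi\wedge\kappa^{m-1}$. Here $\xi$ is a $1$-form on $B^0$ of total type $(1,1)$, with $|\xi|\le C|\tau|/\nu$. The pairing
$$(\theta_1,\theta_2)\mapsto\int_{X^0}Q(\theta_1\wedge\theta_2)\wedge\omega\wedge\kappa^{m-1}$$
is symmetric and positive semidefinite on real $1$-forms of total type $(1,1)$. Apply the Cauchy–Schwarz inequality to the real and imaginary parts of $\xi$, and use $f_*\omega=1$. This bounds the first term by $C\|\tau\|\sqrt I/\nu$. Letting $\nu\to\infty$ gives $\tau=0$.

*Extension across the singular fibres.* Now $\beta$ is closed. Over $U$ we have $\theta-\theta_U=f^*b_U$, where $b_U$ is closed and locally square integrable. So $\beta(b_U)$ is a closed semipositive form of locally finite mass on $U$.

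By (∗), (8) and Lemma 7, $\beta$ has finite mass on $X$. It therefore extends to a closed positive current of degree one. Apply Lemma 6 to a smooth form in its Bott–Chern class. ∎

## 6. Proofs of Theorems 1 and 2

**Proof of Theorem 2.** By Chiose's theorem, $X$ is not in class $\mathcal C$.

In case (A), pass to the Stein factorisation to make the fibres connected. The fibres are pluriclosed and in class $\mathcal C$, hence Kähler. Pull the family back to a Kähler modification of the base. The pullback of the pluriclosed metric is positive on the fibres, so Proposition 4 gives an obstruction class.

In case (B), pull the pluriclosed metric back to the model of Lemma 5 and apply Proposition 8. ∎

**Proof of Theorem 1.** Suppose that $X$ is pluriclosed and non-Kähler. Let $f:X'\to B$ and $\gamma$ be given by Theorem 2. We show that $X$ is neither balanced nor Hermitian-symplectic.

Suppose that $X$ is balanced. Then so is its modification $X'$ [AB]. Let $\Omega$ be a closed strictly positive $(n-1,n-1)$-form on $X'$, and let $T\ne0$ be a closed positive current in $\gamma^{1,1}$.

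The pullback $f^*T$, defined through local potentials, is positive. It is also nonzero: otherwise the potentials of $T$ would be locally bounded and pluriharmonic off the critical values of $f$, forcing $T=0$. Therefore
$$0=\int_{X'}f^*\gamma\wedge\Omega=\int_{X'}f^*T\wedge\Omega>0,$$
a contradiction.

Suppose instead that $X$ has a closed real $2$-form with positive $(1,1)$-part, and let $\Sigma$ be its pullback to $X'$. On a general fibre, of dimension $k$, the expansion used in (5) gives $v=\int\Sigma^k>0$. By the projection formula,
$$v\gamma=f_*\big(f^*\gamma\cup[\Sigma]^k\big)=0 .$$
This contradicts $\gamma\ne0$. ∎

## References

- [AB] L. Alessandrini, G. Bassanelli, *Modifications of compact balanced manifolds*, C. R. Acad. Sci. Paris 320 (1995).
- [AN] R. Arroyo, M. Nicolini, *SKT structures on nilmanifolds*, Math. Z. 302 (2022).
- [Ba] M. L. Barberis, *Complex structures on two-step nilpotent Lie groups*, arXiv preprint, August 2025.
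- [Bl] A. Blanchard, *Sur les variétés analytiques complexes*, Ann. Sci. ENS 73 (1956).
- [Bo] S. Boucksom, *On the volume of a line bundle*, Internat. J. Math. 13 (2002).
- [BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).
- [CKS] E. Cattani, A. Kaplan, W. Schmid, *$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure*, Invent. Math. 87 (1987).
- [Ch] I. Chiose, *Obstructions to the existence of Kähler structures on compact complex manifolds*, Proc. AMS 142 (2014).
- [De] J.-P. Demailly, *Regularization of closed positive currents and intersection theory*, J. Algebraic Geom. 1 (1992).
- [DP] J.-P. Demailly, M. Păun, *Numerical characterization of the Kähler cone of a compact Kähler manifold*, Ann. of Math. 159 (2004).
- [FGV] A. Fino, G. Grantcharov, L. Vezzoni, *Astheno-Kähler and balanced structures on fibrations*, IMRN (2019).
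- [FV1] A. Fino, L. Vezzoni, *Special Hermitian metrics on compact solvmanifolds*, J. Geom. Phys. 91 (2015).
- [FV2] A. Fino, L. Vezzoni, *On the existence of balanced and SKT metrics on nilmanifolds*, Proc. AMS 144 (2016).
- [Hi] H. Hironaka, *Flattening theorem in complex-analytic geometry*, Amer. J. Math. 97 (1975).
- [KK] M. Kashiwara, T. Kawai, *The Poincaré lemma for variations of polarized Hodge structure*, Publ. RIMS 23 (1987).
- [KS] K. Kodaira, D. Spencer, *On deformations of complex analytic structures III*, Ann. of Math. 71 (1960).
- [Ko] J. Kollár, *Higher direct images of dualizing sheaves II*, Ann. of Math. 124 (1986).
- [Kw] J. Kwong, *The Fino–Vezzoni conjecture on homogeneous spaces*, arXiv:2608.08665.
- [LX] B. Lehmann, J. Xiao, *Positivity functions for curves on algebraic varieties*, Algebra Number Theory 13 (2019).
- [Li] C. Li, *Kähler structures for holomorphic submersions*, arXiv:2302.07220.
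- [LZ] T.-J. Li, W. Zhang, *Comparing tamed and compatible symplectic cones and cohomological properties of almost complex manifolds*, Comm. Anal. Geom. 17 (2009).
- [Mo] A. Moriwaki, *Torsion freeness of higher direct images of canonical bundle*, Math. Ann. 276 (1987).
- [Na] N. Nakayama, *Global structure of an elliptic fibration*, Publ. RIMS 38 (2002).
- [P1] *The Fino–Vezzoni conjecture on balanced Bismut torsion-parallel manifolds*, arXiv:2608.13887.
- [P2] *Hermitian connections with parallel torsion and the Fino–Vezzoni conjecture*, arXiv:2609.27809.
- [P3] *The Streets–Tian conjecture on compact homogeneous quotients*, arXiv:2610.25229.
- [PP] G. Pareschi, M. Popa, *Regularity on abelian varieties I*, J. AMS 16 (2003).
- [ST] J. Streets, G. Tian, *A parabolic flow of pluriclosed metrics*, IMRN (2010).
- [To] V. Tosatti, *Transcendental Morse inequality on Kähler manifolds*, arXiv:2608.30153, Theorem 1.1.
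- [Ve] M. Verbitsky, *Rational curves and special metrics on twistor spaces*, Geom. Topol. 18 (2014).
- [WN] D. Witt Nyström, *Duality between the pseudoeffective and the movable cone on a projective manifold*, J. AMS 32 (2019).
- [Zu] S. Zucker, *Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincaré metric*, Ann. of Math. 109 (1979).
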